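\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fam}{\mathfrak{F}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\DeclareMathOperator{\vol}{Vol}

\begin{document}

\title[Danzer sets from projected lattices]
{On Danzer's problem and the area of empty convex bodies amidst central projections of lattices}
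\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Danzer's problem in the plane is equivalent to asking whether $N$ points can meet every convex set of area $C/N$ in the unit square. Independent random points, typical dilates of lacunary sequences and the 1971 construction of Bambah and Woods all reach area of order $(\log N)/N$. We prove that there are $N$ points which meet every convex set of area $(\log N)^{\theta+o(1)}/N$, where $\theta=0.8533\ldots<6/7$ is the solution of $2\cdot3^{-\theta}+6^{-\theta}=1$. Consequently there is a planar Danzer set of growth $T^2(\log T)^{\theta+o(1)}$, and a planar dense forest of visibility $\varepsilon^{-1}(\log \varepsilon^{-1})^{\theta+o(1)}$. The point sets consist of central projections of commensurable three-dimensional lattices and of short vertical progressions. The exponent comes from an elementary lemma about short vectors in sublattices of prime power index.
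\end{abstract}

\maketitle

\section{Introduction}
This paper is about the convex dispersion of a finite set in $[0,1]^d$, that is, the largest volume of a convex body in the cube which has no point of the set in its interior. The convex dispersion of $N$ points is always at least $1/(N+1)$. For point sets of a random nature it is now understood very precisely. Stefanescu \cite{stef} proved that for almost all $\bal$ the first $N$ dilates $\bal a_n$ modulo 1 of a lacunary sequence $(a_n)_{n\in\N}$ have convex dispersion $O((\log N)^2/N)$. Peres and Yang \cite{py} then showed that it is asymptotic to $d(\log N)/N$, and that the same holds almost surely for independent uniform points.

Behind these metric results stands the question, also raised in \cite{stef}, of how small the convex dispersion can be when the points are chosen freely. Danzer asked in 1965 whether a set of finite density in $\R^d$ can meet all convex bodies of volume 1. By a theorem of Solomon and Weiss \cite{sw}, this is the same as asking whether convex dispersion $O(1/N)$ can be attained, which is known as the Danzer--Rogers problem. Bambah and Woods \cite{bw} showed that finite unions of translated lattices never solve Danzer's problem. They also constructed a set which meets all convex bodies of volume 1 and has $O(T^d(\log T)^{d-1})$ points in the ball of radius $T$. Solomon and Weiss lowered this to $O(T^d\log T)$ by means of the random $\varepsilon$-nets of Haussler and Welzl \cite{hw}. In the plane the two bounds agree, and they correspond to convex dispersion $O((\log N)/N)$. We know of no better bound in the published literature. The same logarithm appears in the related theory of dense forests, where Kashkan \cite{kash}, improving on Tsokanos \cite{tsok}, obtained visibility $O(\varepsilon^{-(d-1)}\log\varepsilon^{-1})$. Adiceam's survey \cite{adiceam} describes the history of all these problems.

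Here we show that in the plane the factor $\log N$ can be replaced by $(\log N)^{0.854}$. Our building block is the image of a slab of a lattice in $\R^3$ under the central projection $(w_0,w_1,w_2)\mapsto(w_1/w_0,w_2/w_0)$. For $\Z^3$ this image is a two-dimensional Farey set, and for a random lattice it is the point process which occurs in Marklof's work \cite{marklof} on the local statistics of Farey sets. Every convex body in the plane determines a norm on $\R^3$, and a projected lattice can miss a large body only if it has a short vector in that norm.

Two observations lead to the saving. First, all the bodies for which a given lattice has \emph{two} independent short vectors, in a suitable sense, can be dealt with at negligible cost. One attaches short vertical progressions to a sparse set of projected lattice points; these are local versions of the rows of equally spaced points in the construction of Bambah and Woods. Second, once this is done, lattices which are close enough to each other can only fail through the same vector, and divisibility makes that vector very short. We find three lattices such that vectors of length $e^{-t}$, $e^{-t}$ and $e^{-t/2}$ in them produce a vector of length $e^{-3t}$ in a fourth lattice. Since $3t$ exceeds $t+t+t/2$, iterating this step saves a power of the logarithm.

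\section{Main Result}
Throughout, $\theta=0.8533\ldots$ denotes the real number with
\begin{equation}\label{theta}
2\cdot 3^{-\theta}+6^{-\theta}=1,
\end{equation}
and for $x\ge16$ we put $\Phi(x):=(\log x)^{\theta}(\log\log x)^2$.

\begin{thm}\label{main}
There is an absolute constant $C$ such that for every $N\ge16$ there is a set of at most $N$ points in $[0,1]^2$ which meets every convex body $\mathcal C\subset[0,1]^2$ with
\[
\vol(\mathcal C)\ge C\,\frac{(\log N)^{\theta}(\log\log N)^2}{N}.
\]
\end{thm}

\begin{defin}[Danzer set, dense forest]
A set $Y\subset\R^2$ is a \emph{Danzer set} if it meets every convex body of area $1$. It is a \emph{dense forest with visibility} $V(\varepsilon)$ if it has $O(T^2)$ points in $[-T,T]^2$ as $T\to\infty$, and if for all small $\varepsilon>0$ every line segment of length $V(\varepsilon)$ passes within distance $\varepsilon$ of a point of $Y$.
\end{defin}

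\begin{thm}\label{cons}\leavevmode
\begin{enumerate}
\item[(a)] There is a Danzer set in $\R^2$ with $O(T^2\Phi(T))$ points in $[-T,T]^2$.
\item[(b)] There is a dense forest in $\R^2$ with visibility
\[
O\big(\varepsilon^{-1}(\log\varepsilon^{-1})^{\theta}(\log\log\varepsilon^{-1})^4\big).
\]
\item[(c)] Let $(a_n)_{n\in\N}$ be positive integers with $a_{n+1}\ge(n+1)a_n$, for instance $a_n=n!$. Then there is an $\bal\in[0,1]^2$ such that $\{\bal a_n\}_{n\le N}$ modulo $1$ has convex dispersion $O(\Phi(N)/N)$ as $N\to\infty$.
\end{enumerate}
\end{thm}

\begin{rem}
By \cite{py}, almost every $\bal$ in part (c) gives convex dispersion $(2+o(1))(\log N)/N$. For these lacunary sequences the best dilates thus have a smaller order of dispersion than the typical ones.
\end{rem}

\begin{rem}
These results do not settle Danzer's problem, which asks whether $\Phi$ can be replaced by a constant. They are also confined to the plane. In Step 4 below it is essential that two vectors span a hyperplane of $\R^3$.
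\end{rem}

\section{Notation and Preparations}
We write $f\ll g$ if $f\le Cg$ with an absolute constant $C$. Vectors are printed in bold, $|\bx|$ is the maximum norm, $\#A$ is the cardinality of a set $A$, and $\vol$ is Lebesgue measure. A convex body is a compact convex set with non-empty interior. Vectors in $\R^3$ are written $\bw=(w_0,w_1,w_2)$, and for $w_0>0$ we set
\[
\pi(\bw):=(w_1/w_0,\,w_2/w_0).
\]
Lattices and sublattices have full rank unless stated otherwise. For a lattice $\Lambda\subset\R^3$ we denote by $\det\Lambda$ its covolume, by $\Lambda^*$ its dual, and by $\overline\Lambda:=(\det\Lambda)^{-1/3}\Lambda$ its unimodular rescaling. A norm on $\R^n$ is called \emph{admissible} if its unit ball has volume $2^n$.

We shall use three classical theorems. As in \cite{stef}, the first one serves to pass from convex bodies to simpler shapes.

\begin{thmA}[Hadwiger, \cite{had}]\label{had}
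Every convex body $\mathcal C\subset\R^2$ contains a rectangle of area at least $\vol(\mathcal C)/4$.
\end{thmA}

\begin{thmA}[Minkowski, Mahler; see {\cite[Chapters V and VIII]{cassels}}]\label{mink}
Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of a lattice $\Lambda\subset\R^n$ with respect to an admissible norm. Then $\lambda_1\cdots\lambda_n\le\det\Lambda$, and $\Lambda$ has a basis $\bb_1,\dots,\bb_n$ with $\|\bb_i\|\le\max\{1,i/2\}\lambda_i$.
\end{thmA}

\begin{thmA}[Siegel, \cite{siegel}]\label{sieg}
Let $\Gamma$ be a random unimodular lattice in $\R^3$, distributed according to the unique $\SL_3(\R)$-invariant probability measure. For every Borel set $E\subset\R^3$, the expected number of non-zero vectors of $\Gamma$ in $E$ equals $\vol(E)$.
\end{thmA}

By a \emph{cell} we mean a parallelogram of area $4$ with two vertical sides, that is, a set
\[
B=\{(x_0+\ell s,\ y_0+bs+t/\ell):\ |s|\le1,\ |t|\le1\}
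\]
with $\ell>0$ and $x_0,y_0,b\in\R$. The \emph{$B$-coordinates} $(q,m,z)$ of $\bw\in\R^3$ are defined by
\begin{equation}\label{coord}
\bw=(q,\ x_0q+\ell m,\ y_0q+bm+z/\ell).
\end{equation}
This substitution has determinant one, so $\|\bw\|_B:=\max\{|q|,|m|,|z|\}$ is an admissible norm. For $q>0$ we have
\begin{equation}\label{proj}
\pi(\bw)=(x_0+\ell s,\ y_0+bs+t/\ell)\qquad\text{with }s=m/q,\quad t=z/q.
\end{equation}
If $B\subset[-T,T]^2$ with $T\ge1$, then $|x_0|+\ell\le T$ and $|y_0|+|b|+1/\ell\le T$. Hence
\begin{equation}\label{compare}
T^{-1}\le\ell\le T\qquad\text{and}\qquad|\bw|\le T\|\bw\|_B\quad\text{for all }\bw\in\R^3.
\end{equation}

\begin{lem}\label{cell}
Every convex body of area at least $32$ contains a cell.
\end{lem}
\begin{proof}
By Theorem \ref{had} the body contains a rectangle of area $8$, and hence an ellipse which is the image of the unit disc under an affine map of determinant $2$. After composing with a rotation of the disc, the linear part of this map is lower triangular with positive diagonal. The image of the square $[-2^{-1/2},2^{-1/2}]^2$ is then a cell.
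\end{proof}

\begin{defin}
Let $\|\cdot\|$ be an admissible norm on $\R^3$ and let $r,\kappa\ge0$. We call a lattice $\Lambda\subset\R^3$
\begin{itemize}
\item \emph{balanced} if $\overline\Lambda$ contains three linearly independent vectors of norm at most $10$;
\item \emph{$r$-deep} if $\overline\Lambda$ contains a non-zero vector of norm at most $e^{-r}$;
\item \emph{$\kappa$-flat} if $\overline\Lambda$ contains linearly independent vectors $\bu,\bv$ with
\[
\|\bu\|\,\|\bv\|\max\{\|\bu\|,\|\bv\|\}\le e^{-\kappa}.
\]
\end{itemize}
\end{defin}

None of these properties changes when $\Lambda$ is multiplied by a positive scalar. In terms of $\Lambda$ itself, flatness means that the displayed product is at most $e^{-\kappa}\det\Lambda$ for some independent $\bu,\bv\in\Lambda$.

The next lemma will start a recursion. Its proof is routine and is given in the Appendix.

\begin{lem}\label{base}
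For every $\rho\ge1$ there is a family of $O(\rho^2)$ sublattices of $\Z^3$ such that, for every admissible norm, $\Z^3$ is $\rho$-deep or some member of the family is balanced.
\end{lem}

The following lemma is the source of the exponent $\theta$.

\begin{lem}\label{key}
Let $p$ be a prime, $t=\frac13\log p$ and $\kappa\ge0$. Let $\Lambda\subset\R^3$ be a lattice with basis $\bb_1,\bb_2,\bb_3$, and put
\[
\Lambda(i,j):=\Z p^i\bb_1+\Z p^j\bb_2+\Z\bb_3.
\]
Fix an admissible norm. Suppose that $\Lambda$ and $\Lambda(3,0)$ are $(t+\kappa)$-deep, that $\Lambda(3,1)$ is $(t/2+\kappa)$-deep, and that none of $\Lambda$, $\Lambda(3,0)$, $\Lambda(1,1)$ is $\kappa$-flat. Then $\Lambda(2,0)$ is $(3t+\kappa)$-deep.
\end{lem}
\begin{proof}
We may assume $\det\Lambda=1$, so that $\det\Lambda(i,j)=p^{i+j}$. Write $\eta=e^{-\kappa}\le1$. By hypothesis there are non-zero vectors $\bv\in\Lambda$, $\bu\in\Lambda(3,0)$ and $\bw\in\Lambda(3,1)$ with
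\[
\|\bv\|\le\eta p^{-1/3},\qquad\|\bu\|\le\eta p^{2/3},\qquad\|\bw\|\le\eta p^{7/6}.
\]
We may take $\bv$ primitive in $\Lambda$ and $\bu$ primitive in $\Lambda(3,0)$.

Both $\bu$ and $\bw$ lie in $\Lambda(3,0)$, and
\[
\|\bu\|\,\|\bw\|\max\{\|\bu\|,\|\bw\|\}\le\eta^3p^{2/3+7/6+7/6}\le\eta\det\Lambda(3,0).
\]
As $\Lambda(3,0)$ is not $\kappa$-flat, $\bw=k\bu$ for an integer $k\neq0$. If $\bu\notin\Lambda(3,1)$, then the prime $p$ divides $k$. Therefore
\begin{equation}\label{cases}
\bu\in\Lambda(3,1)\qquad\text{or}\qquad\|\bu\|\le\eta p^{1/6}.
\end{equation}

Suppose that $\bu$ and $\bv$ are linearly independent. In the first case of \eqref{cases}, both $\bu$ and $p\bv$ lie in $\Lambda(1,1)$ and have norm at most $\eta p^{2/3}$. Since $\det\Lambda(1,1)=p^2$, this lattice is $\kappa$-flat. In the second case,
\[
\|\bu\|\,\|\bv\|\max\{\|\bu\|,\|\bv\|\}\le\eta^3p^{1/6-1/3+1/6}\le\eta,
\]
and $\Lambda$ is $\kappa$-flat. Both conclusions are excluded, so $\bu=k'\bv$ for an integer $k'\ne0$.

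If $p\nmid k'$, then $\bv\in\Lambda(3,0)\subset\Lambda(2,0)$. If $p\mid k'$, then $\bu/p$ lies in $\Lambda$ and its coefficient of $\bb_1$ is divisible by $p^2$, so $\bu/p\in\Lambda(2,0)$. In either case $\Lambda(2,0)$ contains a non-zero vector of norm at most
\[
\eta p^{-1/3}=e^{-3t-\kappa}(\det\Lambda(2,0))^{1/3}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}
It is convenient to work in a large square $W:=[-T,T]^2$ and with bodies of constant area. We prove the following statement, and rescale at the end.
\begin{equation}\label{net}
\parbox{0.8\textwidth}{\itshape For every sufficiently large $T$ there is a set $Y_T\subset W$ with $\#Y_T\ll T^2\Phi(T)$ which meets every convex body in $W$ of area at least $32$.}
\end{equation}

\begin{proof}
In Step 1 we iterate Lemma \ref{key} to obtain a family of $O(\Phi(T))$ lattices. For any norm, one of them is balanced or flat unless $\Z^3$ has an extremely short vector. In Step 2 we attach two planar point sets to each lattice. Steps 3 and 4 show that these meet a cell $B$ whenever the lattice is balanced, respectively flat, for $\|\cdot\|_B$. In Step 5 we move all the lattices by one random linear map and count points. Step 6 puts these facts together.

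We assume that $T$ exceeds a suitable absolute constant, and set
\[
\kappa:=4\log\log T,\qquad\eta:=e^{-\kappa}=(\log T)^{-4}.
\]

\medskip
\textbf{Step 1: A family of sublattices:}
For $r\ge0$, call a family of sublattices of $\Z^3$ an \emph{$r$-family} if for every admissible norm the lattice $\Z^3$ is $(r+\kappa)$-deep, or some member of the family is balanced, or some member is $\kappa$-flat. Let $f(r)$ be the least cardinality of an $r$-family. Then $f$ is non-decreasing, and Lemma \ref{base} gives
\begin{equation}\label{start}
f(r)\ll(r+\kappa)^2.
\end{equation}

If $\mathbf A$ is an invertible real $3\times3$ matrix and $\|\cdot\|$ is admissible, then $\bx\mapsto|\det\mathbf A|^{-1/3}\|\mathbf A\bx\|$ is admissible too. Hence the image of an $r$-family under $\mathbf A$ has the defining property above, with $\mathbf A\Z^3$ in place of $\Z^3$. We refer to it as an $r$-family for $\mathbf A\Z^3$.

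Let $p$ be a prime and $t=\frac13\log p$. Let $\Lambda$ have the basis $(1,0,0)$, $(0,p^2,0)$, $(0,0,p^2)$. In the notation of Lemma \ref{key}, all $\Lambda(i,j)$ with $i,j\ge0$ are sublattices of $\Z^3$, and $\Lambda(2,0)=p^2\Z^3$. Form the union of a $t$-family for $\Lambda$, a $t$-family for $\Lambda(3,0)$, a $(t/2)$-family for $\Lambda(3,1)$, and the three lattices $\Lambda$, $\Lambda(3,0)$, $\Lambda(1,1)$. If for some admissible norm no member of this union is balanced or $\kappa$-flat, then all hypotheses of Lemma \ref{key} hold. In that case $p^2\Z^3$, and with it $\Z^3$, is $(3t+\kappa)$-deep. So the union is a $3t$-family, and
\[
f(3t)\le2f(t)+f(t/2)+3.
\]

For $r>10$, Bertrand's postulate provides a prime with $r\le\log p\le r+2$. Thus $F:=f+3/2$ satisfies
\[
F(r)\le2F\Big(\frac{r+2}3\Big)+F\Big(\frac{r+2}6\Big)\qquad(r>10).
\]
We claim that $F(r)\le F(10)(r-1)^\theta$ for all $r\ge2$. For $r\le10$ this follows from monotonicity. For $r>10$ both arguments on the right lie in $[2,r-1]$, so induction on $\lceil r\rceil$ and \eqref{theta} give
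\[
F(r)\le F(10)\bigg(2\Big(\frac{r-1}3\Big)^\theta+\Big(\frac{r-4}6\Big)^\theta\bigg)\le F(10)(r-1)^\theta.
\]
By \eqref{start} we have $F(10)\ll\kappa^2$. We can therefore fix a $(3\log T)$-family $\Fam$, to which we add $\Z^3$ itself, with
\begin{equation}\label{size}
\#\Fam\ll\kappa^2(\log T)^\theta\ll\Phi(T).
\end{equation}

\medskip
\textbf{Step 2: The point sets:}
Let $\Gamma\subset\R^3$ be a unimodular lattice with a given basis. For $i\in\{1,2,3\}$ and $H\in\N$, let $\Gamma_{i,H}$ consist of those vectors of $\Gamma$ whose $i$-th coefficient in this basis is divisible by $H$. Thus $\det\Gamma_{i,H}=H$. Let $\mathfrak D$ be the set of numbers $2^k$, $k\in\Z$, in the interval $[T^{-12},T^{12}]$. We call $(i,H,K,Q,\delta)\in\{1,2,3\}\times\mathfrak D^4$ \emph{allowed} if
\begin{equation}\label{allowed}
H\ge1,\qquad K\ge1,\qquad KQ^3/H\le2^{15}\eta.
\end{equation}
There are $O((\log T)^4)$ allowed tuples. We define
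\begin{align*}
P(\Gamma)&:=\{\pi(\bw):\ \bw\in\Gamma,\ 0<w_0\le45\},\\
R(\Gamma)&:=\bigcup\,\{\pi(\bw)+(0,j\delta):\ \bw\in\Gamma_{i,H},\ 0<w_0\le2Q,\ j\in\Z,\ |j|\le K\},
\end{align*}
where the union runs over all allowed tuples.

To keep the parameters in Step 4 within the range of $\mathfrak D$, we need a mild Diophantine condition. We call $\Gamma$ \emph{regular} if
\begin{equation}\label{regular}
|\bw|\ge T^{-1}\qquad\text{and}\qquad|\xi_2|\ge T^{-1}(1+|\bxi|)^{-3}
\end{equation}
for all non-zero $\bw\in\Gamma$ and all non-zero $\bxi=(\xi_0,\xi_1,\xi_2)\in\Gamma^*$. If $\Gamma$ is regular and $B\subset W$ is a cell, then by \eqref{compare}
\begin{equation}\label{notdeep}
\|\bw\|_B\ge T^{-2}\qquad\text{for all non-zero }\bw\in\Gamma.
\end{equation}

\medskip
\textbf{Step 3: Balanced lattices:}
Let $B$ be a cell and let $\Gamma$ be balanced for $\|\cdot\|_B$. We show that $P(\Gamma)$ meets $B$.

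Expand the vector with $B$-coordinates $(30,0,0)$ in three independent vectors of $\Gamma$ of norm at most $10$, and round the coefficients to the nearest integers. This changes each $B$-coordinate by at most $15$. We obtain a vector $\bw\in\Gamma$ with $15\le q\le45$ and $|m|,|z|\le15\le q$. Then $\pi(\bw)\in P(\Gamma)$, and $\pi(\bw)\in B$ by \eqref{proj}.

\medskip
\textbf{Step 4: Flat lattices:}
Let $B\subset W$ be a cell, and let $\Gamma$ be regular and $\kappa$-flat for $\|\cdot\|_B$. We show that $R(\Gamma)$ meets $B$.

Choose independent $\bu,\bv\in\Gamma$ such that
\[
\sigma:=\|\bu\|_B\|\bv\|_B\qquad\text{and}\qquad\mu:=\max\{\|\bu\|_B,\|\bv\|_B\}
\]
satisfy $\sigma\mu\le\eta\le1$. Since $\sigma\le\mu^2$, we have $\sigma\le1$. By \eqref{notdeep} we have $\sigma\ge T^{-2}\mu$, and so $\mu\le T$. Let $L:=\Gamma\cap(\R\bu+\R\bv)$, a lattice of rank two.

\textit{Step 4.1: Projection of $L$:}
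Let $\varphi(\bw):=(q,m)$ denote the first two $B$-coordinates of $\bw$, and let $\bxi$ be the cross product of the two vectors of a basis of $L$. Since $\Gamma$ is unimodular, $\bxi$ is a non-zero vector of $\Gamma^*$. Moreover $\bu\times\bv$ is a non-zero integer multiple of $\bxi$, so
\[
|\bxi|\le2|\bu|\,|\bv|\le2T^2\sigma\le2T^2.
\]
By \eqref{coord}, the images under $\varphi$ of the two basis vectors have determinant $\xi_2/\ell$. It follows from \eqref{regular} and \eqref{compare} that $\varphi$ maps $L$ bijectively onto a lattice in $\R^2$ of covolume
\[
\Delta=|\xi_2|/\ell\ge T^{-2}(3T^2)^{-3}\ge T^{-9}.
\]

Write $\bu$ and $\bv$ in $B$-coordinates. The three $2\times2$ minors of this pair have absolute value at most $2\sigma$, and the minor $\det(\varphi(\bu),\varphi(\bv))$ is a non-zero integer multiple of $\Delta$. In particular $\Delta\le2\sigma$. If $\bw\in L$ has $B$-coordinates $(q,m,z)$, then expanding $\det(\bw,\bu,\bv)=0$ gives
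\begin{equation}\label{slope}
|z|\le G\max\{|q|,|m|\},\qquad\text{where }G:=4\sigma/\Delta\in[2,4T^9].
\end{equation}

\textit{Step 4.2: Choice of the parameters:}
Let $\nu_1\le\nu_2$ be the successive minima of $\varphi(L)$ for the maximum norm. By Theorem \ref{mink}, $L$ has a basis $\be,\bff$ with $|\varphi(\be)|\le\nu_1$ and $|\varphi(\bff)|\le\nu_2$, and
\[
\nu_1\nu_2\le\Delta\le2\nu_1\nu_2.
\]
As $\varphi(\bu)$ and $\varphi(\bv)$ are independent, $\nu_2\le\mu$. Consequently
\[
T^{-5}\le(\Delta/2)^{1/2}\le\nu_2\le T\qquad\text{and}\qquad1\le\nu_2/\nu_1\le2\nu_2^2/\Delta\le2T^{11}.
\]
Hence we can choose $H,K,Q,\delta\in\mathfrak D$, with $H,K\ge1$, such that
\[
H\le\frac{\nu_2}{\nu_1}<2H,\qquad G\le K<2G,\qquad6\nu_2\le Q<12\nu_2,\qquad\frac1\ell\le\delta<\frac2\ell.
\]
The vector $\be$ is primitive in $L$, and therefore in $\Gamma$. So there is an index $i$ for which its $i$-th coefficient in the given basis of $\Gamma$ is odd. The tuple $(i,H,K,Q,\delta)$ is allowed, because
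\[
\frac{KQ^3}{H}\le\frac{8\sigma}{\Delta}\cdot(12\nu_2)^3\cdot\frac{2\nu_1}{\nu_2}
=27648\,\sigma\nu_2\,\frac{\nu_1\nu_2}{\Delta}\le2^{15}\sigma\mu\le2^{15}\eta.
\]

\textit{Step 4.3: A point in the cell:}
Since $H$ is a power of two and the $i$-th coefficient of $\be$ is odd, there is an integer $0\le c<H$ with $\bff+c\be\in\Gamma_{i,H}$. The vectors $H\be$ and $\bff+c\be$ both belong to $L\cap\Gamma_{i,H}$. Their images under $\varphi$ are independent and have maximum norm at most $\nu_2$ and $2\nu_2$, respectively. Rounding coefficients as in Step 3, we find $\bw\in L\cap\Gamma_{i,H}$ with
\[
|\varphi(\bw)-(Q,0)|\le\tfrac32\nu_2\le Q/4.
\]
The $B$-coordinates of $\bw$ thus satisfy $0<q\le2Q$ and $|m|\le q$. By \eqref{slope} they also satisfy $|z|\le Gq$.

By \eqref{proj}, the vertical line through $\pi(\bw)$ cuts $B$ in a segment of length $2/\ell$, and the midpoint of this segment is at distance $|z|/(q\ell)\le G/\ell\le K\delta$ from $\pi(\bw)$. As $K$ is an integer, one of the points $\pi(\bw)+(0,j\delta)$ with $|j|\le K$ is within distance $\delta/2<1/\ell$ of the midpoint. This point lies in $R(\Gamma)\cap B$.

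\medskip
\textbf{Step 5: Counting:}
Fix a basis of each $\Lambda\in\Fam$, and define $\Lambda_{i,H}$ as in Step 2. Choose $D\in\N$ such that the finitely many lattices $\Lambda$ and $\Lambda_{i,H}$, with $\Lambda\in\Fam$ and $1\le H\in\mathfrak D$, all contain $D\Z^3$. Each of them is then preserved by the group $\mathcal G$ of matrices in $\SL_3(\Z)$ which are congruent to the identity modulo $D$. This group has finite index in $\SL_3(\Z)$. Let $g\mathcal G$ be a random element of $\SL_3(\R)/\mathcal G$, distributed according to the invariant probability measure.

For $\Lambda\in\Fam$ consider $\Gamma=g\overline\Lambda$ with the induced basis. The lattices $\Gamma$ and $\Gamma_{i,H}=(\det\Lambda)^{-1/3}g\Lambda_{i,H}$ depend only on the coset $g\mathcal G$. The unimodular lattices $\Gamma$, $\Gamma^*$ and $H^{-1/3}\Gamma_{i,H}$ have $\SL_3(\R)$-invariant distributions, so Theorem \ref{sieg} applies to each of them.

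The vectors which violate the first condition in \eqref{regular} form a set of volume $8T^{-3}$. Those which violate the second form a set of volume at most
\[
2T^{-1}\int_{\R^2}(1+|\bx|)^{-3}\,d\bx\ll T^{-1}.
\]
By \eqref{size}, the probability that $g\overline\Lambda$ fails to be regular for some $\Lambda\in\Fam$ is therefore $O(\Phi(T)/T)$, which is less than $1/2$.

For any translate $W'$ of $W$, the cone $\{\bw:0<w_0\le h,\ \pi(\bw)\in W'\}$ has volume $4T^2h^3/3$. Hence $\mathbb E\,\#(P(\Gamma)\cap W)\ll T^2$. Summing over all allowed tuples and using \eqref{allowed}, we also get
\[
\mathbb E\,\#(R(\Gamma)\cap W)\le\sum(2K+1)\,\frac{4T^2(2Q)^3}{3H}\ll(\log T)^4\,\eta\,T^2=T^2.
\]
It follows from \eqref{size} that the set
\[
Y_T:=W\cap\bigcup_{\Lambda\in\Fam}\big(P(g\overline\Lambda)\cup R(g\overline\Lambda)\big)
\]
has expected cardinality $O(T^2\Phi(T))$. By Markov's inequality, its cardinality is at most twice the expectation with probability at least $1/2$. We can thus fix $g$ such that $\#Y_T\ll T^2\Phi(T)$ and all the lattices $g\overline\Lambda$, $\Lambda\in\Fam$, are regular.

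\medskip
\textbf{Step 6: Convex sets:}
Let $\mathcal C\subset W$ be a convex body of area at least $32$. By Lemma \ref{cell} it contains a cell $B$. The lattice $g\Z^3$ is regular, so by \eqref{notdeep} it is not $(3\log T+\kappa)$-deep for $\|\cdot\|_B$. Since $g\Fam$ is a $(3\log T)$-family for $g\Z^3$, there is a $\Lambda\in\Fam$ such that $g\overline\Lambda$ is balanced or $\kappa$-flat for this norm. By Step 3 or Step 4, the set $Y_T$ meets $B$. This proves \eqref{net}.

Let $C_1\ge1$ be such that $\#Y_T\le C_1T^2\Phi(T)$. For large $N$ put $T^2=N/(C_1\Phi(N))$. Then $T\le N$, so $\#Y_T\le N$. Mapping $W$ onto $[0,1]^2$ by a similarity, we obtain a set which meets every convex body in $[0,1]^2$ of area at least $8/T^2=8C_1\Phi(N)/N$. The finitely many remaining values of $N$ are covered by enlarging $C$.
\end{proof}

\section{Proof of Theorem \ref{cons}}
Part (a) is an instance of the equivalence proved by Solomon and Weiss \cite{sw}; we include the short argument. Parts (b) and (c) use the standard devices of superposing periodic sets and of nested intervals.

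\begin{proof}
\textbf{Part (a):}
Fix $k_0$ such that \eqref{net} holds for all $T\ge2^{k_0}$, and let
\[
Y:=Y_{2^{k_0}}\cup\bigcup_{k>k_0}\{\bx\in Y_{2^k}:|\bx|>2^{k-2}\}.
\]
For large $T$, only the indices with $2^k<4T$ contribute points to $[-T,T]^2$. So $Y$ has $O(T^2\Phi(T))$ points there.

Let $\mathcal C$ be a convex body of area $512$, and let $\bx_0\in\mathcal C$ maximize $|\bx_0|$. If $|\bx_0|\le2^{k_0}$, then $Y_{2^{k_0}}$ meets $\mathcal C$. Otherwise take $k>k_0$ with $2^{k-1}<|\bx_0|\le2^k$. The body $\frac34\bx_0+\frac14\mathcal C\subset\mathcal C$ has area $32$, so it contains a point $\bx\in Y_{2^k}$. This point satisfies $|\bx|\ge|\bx_0|/2>2^{k-2}$, and hence belongs to $Y$. Thus $512^{-1/2}Y$ is a Danzer set with the required growth.

\medskip
\textbf{Part (b):}
For all large $k$ put $T_k=2^{2^k}$ and $s_k=k\,\Phi(T_k)^{1/2}$, and consider the periodic set
\[
Z_k:=s_k\,(Y_{T_k}+T_k\Z^2).
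\]
A set of diameter at most $T_k/2$ can be moved into $[-T_k,T_k]^2$ by a vector of $T_k\Z^2$. Hence every translate of $Z_k$ meets each convex body of area at least $32s_k^2$ and diameter at most $s_kT_k/2$. The mean number of points of $Z_k$ per unit area is $O(k^{-2})$.

Translate each $Z_k$ by an independent random vector, uniformly distributed modulo $s_kT_k\Z^2$, and let $Z$ be the union of these translates. The distribution of $Z$ is translation invariant, and the expected number of its points in a unit square is finite. By Wiener's ergodic theorem \cite{wiener}, the averages of $\#(Z\cap(\bx+[0,1]^2))$ over $\bx$ in large discs about the origin converge almost surely to a finite limit. We fix a realization of $Z$ for which this holds. It has $O(T^2)$ points in $[-T,T]^2$.

Given a small $\varepsilon>0$, let $k$ be minimal with $T_k\ge\varepsilon^{-2}$. Then $T_k\le\varepsilon^{-4}$, so
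\[
s_k^2\ll(\log\varepsilon^{-1})^\theta(\log\log\varepsilon^{-1})^4.
\]
The $\varepsilon$-neighbourhood of a segment of length $32s_k^2/\varepsilon$ contains a rectangle of that length and of width $\varepsilon$. This rectangle has area $32s_k^2$, and for small $\varepsilon$ its diameter is at most $s_kT_k/2$. So it meets $Z$.

\medskip
\textbf{Part (c):}
Choose points $\bx_n\in[0,1]^2$ such that, for each $k\ge4$, the set $\{\bx_n:2^k\le n<2^{k+1}\}$ contains the set given by Theorem \ref{main} for $N=2^k$. Let $x_n$ be one of the two coordinates of $\bx_n$. We choose nested closed intervals $I_n$ with
\[
a_nI_n=j_n+x_n+[0,4/(n+1)],\qquad j_n\in\Z.
\]
This is possible because $a_{n+1}I_n$ has length at least $4$. Doing this for both coordinates and reducing modulo $1$, we obtain $\bal\in[0,1]^2$ such that, modulo $1$, the point $\bal a_n$ is within Euclidean distance $6/n$ of $\bx_n$ for every $n$.

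Let $N\ge32$, and take $k$ with $2^{k+1}\le N<2^{k+2}$. Let $\mathcal C\subset[0,1]^2$ be a convex body of area $A\ge C'\Phi(N)/N$, where $C'$ is a large constant. By Theorem \ref{had} it contains a rectangle of area at least $A/4$. The sides of this rectangle are at most $\sqrt2$, and hence at least $A/6$. The concentric rectangle with half the side lengths has area at least $A/16$, so it contains some $\bx_n$ with $2^k\le n<2^{k+1}$. The distance from $\bx_n$ to the boundary of the larger rectangle is at least $A/24>24/N\ge6/n$. Therefore $\bal a_n$ modulo $1$ lies in the interior of $\mathcal C$.
\end{proof}

\section{\textbf{Appendix:} Proof of Lemma \ref{base}}

\begin{proof}
The family consists of the lattices
\[
\Lambda=\{\bw\in\Z^3:\ 2^i\mid w_a,\ 2^j\mid w_b\},
\]
where $0\le j\le i\le5\rho$ are integers and $a,b\in\{0,1,2\}$ are distinct. There are $O(\rho^2)$ of them, and $\det\Lambda=2^{i+j}$.

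Fix an admissible norm for which $\Z^3$ is not $\rho$-deep, and let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $\Z^3$. By Theorem \ref{mink} we have $\lambda_1\lambda_2\lambda_3\le1$, and $\Z^3$ has a basis with $\|\bb_n\|\le2\lambda_n$ for $n=1,2,3$. In particular $\lambda_3/\lambda_1\le\lambda_1^{-3}<e^{3\rho}$. So we can choose $0\le j\le i\le5\rho$ with
\[
2^i\le\lambda_3/\lambda_1<2^{i+1},\qquad2^j\le\lambda_3/\lambda_2<2^{j+1}.
\]
The vectors $\bb_1,\bb_2$ are linearly independent modulo $2$. Hence we can choose $a\neq b$ such that the coordinate of $\bb_1$ with index $a$ is odd, and the $2\times2$ minor of $\bb_1,\bb_2$ in the coordinates $a,b$ is odd as well. We exhibit three vectors in the corresponding lattice $\Lambda$.

The first is $2^i\bb_1$. For the second, choose $0\le c<2^{i-j}$ such that coordinate $a$ of $\bb_2+c\bb_1$ is divisible by $2^{i-j}$, and take $2^j(\bb_2+c\bb_1)$. For the third, use the odd minor to choose $0\le c_1,c_2<2^j$ such that coordinates $a$ and $b$ of $\bb_3+c_2\bb_2+c_1\bb_1$ are divisible by $2^j$. Then add $2^jc'\bb_1$, with a suitable $0\le c'<2^{i-j}$, to make coordinate $a$ divisible by $2^i$.

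These three vectors are linearly independent. Each has norm at most
\[
\|\bb_3\|+2^j\|\bb_2\|+2^i\|\bb_1\|\le6\lambda_3.
\]
Finally $\det\Lambda>\lambda_3^2/(4\lambda_1\lambda_2)\ge\lambda_3^3/4$. Since $6\cdot4^{1/3}<10$, the lattice $\Lambda$ is balanced.
\end{proof}

\end{document}
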